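\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fM}{\mathfrak{M}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ob}{Ob}
\title{The Integral Arnol'd Conjecture by a Rank Estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

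Let $(M^{2n},\omega)$ be a closed connected symplectic manifold, and let $N\geq0$ generate $c_1(\pi_2(M))$. Fix a Hamiltonian $H$ whose time-one map $\phi_H$ is nondegenerate, and write $\cP$ for the set of its contractible $1$-periodic orbits. Grade $H_*(M;\Z)$ by $\Z/2N$. In degree $i$, let $b_i$ be its rank and $t_i$ the least number of generators of its torsion. By Smith normal form and universal coefficients,
\[
\rk_N(M)=\sum_{i\in\Z/2N}(b_i+2t_i)
\]
is the minimal rank of a $\Z/2N$-graded cochain complex of free $\Z$-modules with cohomology $H^*(M;\Z)$. We give a new proof of the following theorem of Rezchikov \cite{Rez} and Bai--Xu \cite{BX2}.

\begin{theorem}[Integral Arnol'd Conjecture]\label{thm:main}
$|\mathrm{Fix}(\phi_H)|\geq|\cP|\geq\rk_N(M)$.
\end{theorem}

The proofs in \cite{Rez,BX2,BX3} construct a Floer complex over $\Z$. They build infinitely many global Kuranishi charts, related to one another by stabilizations and changes of group, and smooth them compatibly by equivariant smoothing theory. They then apply the transversality theory of \cite{Parker,BX1}, which rests on straightenings and canonical Whitney stratifications. Three changes make these steps unnecessary.

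\begin{enumerate}
\item \emph{We bound the rank of one integer matrix.} The matrix counts spheres with one neck for each capped orbit in an action window. It is a quasi-isomorphism between finite complexes, and each neck contributes a summand of rank at most one. No Floer differential, continuation map, Morse trajectory or Novikov ring appears.
\item \emph{The charts are families of complex orbifolds from the start.} They are open sets in vector bundles over spaces of rational curves, and at a broken neck they are products, with no stabilization. Only the Kuranishi section fails to be smooth, so no space has to be smoothed.
\item \emph{Transversality is one application of Sard's theorem.} A single finite-dimensional family of perturbations respects all the products, so we need no transversality condition that survives an induction.
\end{enumerate}

The analysis that we quote is that of Floer theory over $\mathbb Q$: Gromov--Floer compactness, and the gluing and orientation theorem stated in Section \ref{sec:gluing}. We also use classical facts about stable maps and invariants of finite groups. No result of \cite{Rez,BX1,BX2,BX3} is used.

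Several ideas are borrowed. Spheres with a long Hamiltonian neck come from \cite{PSS}. Filippenko--Wehrheim \cite{FW} showed that over $\mathbb Q$ one can omit the Floer differential and rely on a triangularity argument. Perturbing by equivariant complex polynomials, and the dimension count in Lemma \ref{lem:FO}, are due to Fukaya--Ono \cite{FO2}. Stabilizing domains by sections of a line bundle is the idea of Abouzaid--McLean--Smith \cite{AMS}. Our inhomogeneous terms are of the kind used in \cite{Rez}, where they are credited to McLean. The weights and the line bundle of Section \ref{sec:base} are modelled on \cite{Cos} and \cite{Giv}.

\begin{remark}
The statement in \cite[Theorem 1]{Rez} does not name a grading. The Floer complex of that paper is $\Z/2N$-graded, and this is the grading in \cite[Theorem A]{BX2}. If $N=0$ or $N>n$, the bound equals the $\Z$-graded one. In general the $\Z$-graded statement is false \cite{OAI}. Section \ref{sec:example} gives a short example, by the method of that paper.
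\end{remark}

\section{Basic Notions}

\subsection{Conventions}

We put $S^1=\R/\Z$, $\omega(X_H,\cdot)=-dH$ and $\|H\|=\max|H|$. A loop $x$ with capping disc $\bar x$ has action $\int H_t(x(t))\,dt-\int_{\bar x}\omega$.

By nondegeneracy, small changes of $\omega$ and $H$ do not change $|\cP|$, and they do not change $N$. As in \cite{BX2}, we make $[\omega]$ rational and rescale $(\omega,H)$ so that $[\omega]$ is integral. We then add to $H$ a small function that is locally constant near the graphs of the orbits, so that distinct orbits in $\cP$ have distinct actions modulo $\Z$. The set $\Spec$ of actions of capped orbits is now a union of $|\cP|$ cosets of $\Z$, and each of its elements determines an orbit. Fix a compatible almost complex structure $J$. Nonconstant $J$-spheres have energy at least $1$.

\subsection{The rank of a quasi-isomorphism}

\begin{lemma}\label{lem:rank}
Let $\Phi:C\to C'$ be a quasi-isomorphism of $\Z/2N$-graded complexes of free abelian groups of finite total rank, whose homology has invariants $b_i,t_i$. Then $\rank\Phi\geq\sum_i(b_i+2t_i)$.
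\end{lemma}

\begin{proof}
Let $Z_i\subset C_i$ be the cycles, and $T_i\subset Z_i$ the cycles whose class is torsion. The rank of $\Phi$ on $C_i$ is at least the sum of the ranks of the induced maps on $T_i$, $Z_i/T_i$ and $C_i/Z_i$. The free group $\Phi(T_i)$ surjects onto the torsion of $H_i(C')$, so the first rank is at least $t_i$. The second is $b_i$. The differential identifies $C_i/Z_i$ with a subgroup of finite index in $T_{i-1}$, so the third is at least $t_{i-1}$.
\end{proof}

\subsection{Admissible sections}

An \emph{orbifold over a cube} is the preimage $U$ of $[0,1]^r$ under a holomorphic submersion $q=(q_j)$ from a Hausdorff, second countable complex orbifold to $\C^r$. A point $y\in U$ has a chart in $\C^d\times[0,1]^r$, centered at $(0,q(y))$, with the isotropy group $\Gamma$ acting linearly on $\C^d$. A holomorphic bundle $F$ is there a product with the representation $F_y$. Functions and sections on orbifolds are always invariant in charts. A point is \emph{free} if its isotropy is trivial.

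\begin{definition}
A section of $F$ is \emph{admissible} if it is locally a finite sum $\sum\varphi_i\sigma_i$, where the $\varphi_i$ are smooth complex functions and the $\sigma_i$ are holomorphic sections.
\end{definition}

The equivariant polynomial maps $\C^d\to F_y$ form a finitely generated module over the invariant polynomials. Let $P_1,\dots,P_g$ be generators. By interpolation on an orbit, they span $F_y$ at each free point. They also generate the holomorphic sections near every point of the chart, because analytification commutes with finite direct images and with taking invariants. So the admissible sections in the chart are the sums $\sum c_iP_i$ with smooth invariant coefficients.

\begin{lemma}[Fukaya--Ono]\label{lem:FO}
The set $Z=\{(x,c)\in\C^d\times\C^g: x\text{ free},\ \sum c_iP_i(x)=0\}$ is a submanifold of real codimension $\dim_\R F_y$. The set $\overline Z\setminus Z$ is a finite union of submanifolds of real codimension at least $\dim_\R F_y+2$.
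\end{lemma}

\begin{proof}
$Z$ is a complex algebraic vector bundle over the Zariski open set of free points. Hence $\overline Z\setminus Z$ is a complex algebraic set of smaller dimension.
\end{proof}

\begin{lemma}\label{lem:proj}
Let $A$ be an admissible endomorphism of $F$ with no eigenvalue on the circle $|z-1|=\frac12$. Then the spectral projection $\Pi$ for the inside of this circle is admissible. Near $y$, the map $\Pi(y)$ trivializes the image $G$ of $\Pi$, and identifies the admissible sections with values in $G$ with all admissible maps to $G_y$.
\end{lemma}

\begin{proof}
Admissible endomorphisms form an algebra. By Cayley--Hamilton, $(z-A)^{-1}$ is a polynomial in $A$ with smooth invariant coefficients, and so is its contour integral $\Pi$. For the same reason, the inverse of $A'=\Pi(y)\Pi|_{G_y}$ is admissible near $y$. An admissible map $P$ to $G_y$ thus corresponds to the admissible section $\Pi A'^{-1}P$.
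\end{proof}

\subsection{Coherent choices}

Fix $m\geq1$. An \emph{interval} is a pair $I=(i,l)$ with $0\leq i<l\leq m+1$. A \emph{system} consists of spaces $Y_I$ with functions $q_j:Y_I\to[0,1]$ for $i<j<l$, and an identification of each \emph{face} $\{q_j=0\}\subset Y_{il}$ with an open subset of $Y_{ij}\times Y_{jl}$. These identifications must be associative and preserve the other functions $q_{j'}$. Every point is then a tuple of \emph{pieces}, none of which lies on a face. Our spaces will be locally compact, second countable, Hausdorff orbispaces. When they are orbifolds over cubes, we require the identifications to be holomorphic.

Bundles $F_I\to Y_I$ are \emph{additive} if they come with associative identifications $F_{il}=F_{ij}\boxplus F_{jl}$ on the faces. A family of sections is \emph{coherent} if $\sigma_{il}=\sigma_{ij}\boxplus\sigma_{jl}$ on the faces. We use the same word for bundle maps, subbundles and metrics, and we often omit $I$.

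\begin{lemma}\label{lem:coh}
Consider sections of additive bundles, or maps between such bundles. Let $C_I\subset Y_I$ be closed sets with
\begin{equation}\label{eq:C}
C_{il}\cap\{q_j=0\}\subset C_{ij}\times C_{jl}.
\end{equation}
\begin{enumerate}
\item[(a)] A continuous, smooth or admissible germ at one piece of a point belongs to a coherent family of the same kind that vanishes near the other pieces.
\item[(b)] A coherent continuous family on the $C_I$ extends to one on the $Y_I$.
\item[(c)] If the $Y_I$ are orbifolds over cubes and the $C_I$ are compact, such a family is a uniform limit on the $C_I$ of coherent smooth families. For holomorphic bundles these can be taken admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
We induct on $l-i$. The choices for shorter intervals prescribe a section $\sigma$ on the union of the faces of $Y_I$, and we first note that it extends. By partitions of unity and averaging, this is a question in a chart. In the continuous case use Tietze's theorem. Otherwise use
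\[
\sum_{S\neq\emptyset}(-1)^{|S|+1}\,\sigma|_{q_j=0\text{ for }j\in S},
\]
where $S$ runs over sets of faces through the center of the chart. This formula preserves smoothness and admissibility.

For (a), suppose the piece lies in $Y_{I_0}$. Cut the germ off away from the faces, take zero for all intervals not containing $I_0$, and extend. For (b), extend at each stage from the union of $C_I$ and the faces; the two prescriptions agree by \eqref{eq:C}. For (c), any extension from the faces is already a good approximation on the part of $C_I$ near them. Patch it with sections that are constant in small charts disjoint from the faces.
\end{proof}

The same induction produces coherent Hermitian metrics and coherent sections of additive affine bundles.

\section{Global Kuranishi charts for spheres with necks}

\subsection{One neck for each capped orbit}

Fix an integer $R\geq1$. Let $A_1>\dots>A_m$ be the elements of $\Spec$ in $[-\|H\|,R+\|H\|+1]$, and let $y_j$ be the orbit with action $A_j$. If $\cP$ is empty, put $m=1$ and $A_1=0$, and agree that no map converges to $y_1$. In either case
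\begin{equation}\label{eq:m}
m\leq|\cP|\,(R+2\|H\|+2)+1 .
\end{equation}
Choose $\delta>0$ such that $6\delta$ is less than $1$ and less than every gap in $\Spec$. By Arzel\`a--Ascoli there is $\epsilon\in(0,1)$ such that a capped loop with $\int|x'-X_H|^2<\epsilon$ has action within $\delta$ of $\Spec$. Choose an integer $\ell$ with $(\ell-4)\epsilon>R+2\|H\|$.

\paragraph{Domains.}
For $I=(i,l)$, take spheres with coordinates $z_j=e^{2\pi(s+\sqrt{-1}t)}$, $i\leq j<l$, and glue them by
\[
z_j=e^{-2\pi\ell}q_jz_{j-1}\qquad(i<j<l).
\]
This gives a chain of spheres $S_q\subset(\CP^1)^{l-i}$, with a node for each $q_j=0$ and with \emph{poles} $(0,\dots,0)$ and $(\infty,\dots,\infty)$. Let $q_j\in[0,1]$. The $j$th \emph{core} is the cylinder $Z_j=\{0\leq s\leq\ell\}$ in the coordinate $z_j$. Between $Z_{j-1}$ and $Z_j$ lies the $j$th \emph{neck}, of length $-\frac1{2\pi}\log q_j$.

The disc before $Z_i$ is a \emph{cap} if $i=0$. Otherwise we regard it as half of neck $i$ and put $q_i=0$. Likewise, the disc after $Z_{l-1}$ is a cap if $l=m+1$, and is otherwise half of neck $l$, with $q_l=0$. When $q_j=0$, the node or pole in neck $j$ is the $j$th \emph{cut}.

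\begin{definition}
A \emph{domain} consists of $q$, a genus zero nodal curve $\Sigma$ with smooth marked points $p_\pm$, and a holomorphic map $\pi:\Sigma\to S_q$ sending $p_\pm$ to the poles. The map collapses finitely many trees of \emph{bubbles} to points other than cuts, and identifies the union of the other, \emph{main}, components with $S_q$. Each cap is also labelled by a \emph{level} in $\{1,\dots,R\}$.
\end{definition}

\paragraph{Trajectories.}
Fix a smooth $h:[0,1]\to[0,1]$ with $h=1$ on $[0,\frac12]$ and $h(1)=0$. Put $h_j=h(q_j)$, $h_0=h_1$ and $h_{m+1}=h_m$. Define a function $\beta$ of $s$ on $S_q$, using fixed monotone cutoffs, as follows. It equals $h_j$ on neck $j$. On $Z_j$ it passes from $h_j$ to $h_{j+1}$ within $2\leq s\leq3$. On each cap it falls to zero before reaching the pole.

We consider finite energy maps $u:\Sigma\setminus\{\text{cuts}\}\to M$ that converge to $y_j$ at the $j$th cut and solve
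\begin{equation}\label{eq:floer}
(du-X_H\otimes\pi^*(\beta\,dt))^{0,1}=0 .
\end{equation}
Constant bubbles must have at least three special points. Up to an additive constant, the \emph{action} along $u$ is
\[
a(s)=\beta(s)\int H_t(u(s,t))\,dt-(\text{$\omega$-area of $u$ to the left of $s$, bubbles included}).
\]
We call $u$ a \emph{trajectory} if the constant can be chosen so that $a=A_j$ at each cut $j$, and $a$ equals the level at the marked point of each cap. For $s<s'$ the energy identity reads
\begin{equation}\label{eq:energy}
a(s)-a(s')=(\text{energy between $s$ and $s'$})-\int_s^{s'}\!\!\int\beta'H_t(u)\,dt\,ds .
\end{equation}
So all trajectories have energy at most some integer $E_0$.

Let $Y_I$ be the space of trajectories with the Gromov topology. As usual \cite{FO1,Pardon}, it is locally the quotient, by a finite automorphism group, of a space carrying a continuous family of domains. The $Y_I$ form a system.

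Let $a_j^-$ be the mean of $a$ over $\ell-2\leq s\leq\ell-1$ in $Z_{j-1}$, and $a_j^+$ its mean over $1\leq s\leq2$ in $Z_j$. Averaging makes these functions continuous under bubbling. Let $\dev_j$ be the larger of the numbers $|a_j^\pm-A_j|$; on a half neck only one is defined. Put
\[
X_I=\{u\in Y_I:\ \dev_j\leq3\delta\text{ for each neck with }q_j<\tfrac12\}.
\]

\begin{lemma}\label{lem:compact}
$X_I$ is compact, and $X_{il}\cap\{q_j=0\}=X_{ij}\times X_{jl}$. An element of $X_I$ has no bubble on a neck with $q_j<\frac12$.
\end{lemma}

\begin{proof}
The product formula is immediate. By \eqref{eq:energy}, a neck with $q_j<\frac12$, extended by one unit into each adjacent core, has energy at most $6\delta$. This is too little for a nonconstant sphere or Floer cylinder. So in a Gromov--Floer limit with $q_j\to0$, the neck becomes two half-cylinders asymptotic to one orbit. Its action is within $3\delta$ of $A_j$, and hence equals $A_j$. The same argument applies to half necks. The limit therefore lies in $Y_I$, in which $X_I$ is closed.
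\end{proof}

\begin{lemma}\label{lem:pigeon}
If $u\in Y_{0,m+1}$ has all $q_j\leq\frac12$, then $\dev_j(u)\leq\delta$ for some $j$.
\end{lemma}

\begin{proof}
Between the caps $\beta=1$, so $a$ is nonincreasing there. It lies in $[1-\|H\|,R+\|H\|]$, since it increases by at most $\|H\|$ across a cap. By the choice of $\ell$, the part $2\leq s\leq\ell-2$ of each core $Z_j$ contains a unit cylinder of energy less than $\epsilon$. On some circle in this cylinder, $a$ is within $\delta$ of a value $A_{\kappa(j)}$.

The map $\kappa:\{0,\dots,m\}\to\{1,\dots,m\}$ is nondecreasing. For the least $j\geq1$ with $\kappa(j)\leq j$, we have $j\leq\kappa(j-1)\leq\kappa(j)\leq j$. So $a$ stays within $\delta$ of $A_j$ between the chosen circles in $Z_{j-1}$ and $Z_j$.
\end{proof}

\subsection{Stabilizing the domains}\label{sec:base}

A \emph{weighted domain} has a positive integer weight on each bubble, with total weight at most $3E_0$. In families, weights add when bubbles merge, and are dropped when bubbles merge with a main component. A trajectory gives a bubble $C$ the weight
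\[
3\,\omega(u|_C)+\#\{\text{special points of }C\}-2 .
\]
These weights are positive and obey these rules.

Let $\fM_I$ be the stack of weighted domains, where we now allow complex $q$. Without weights and levels, it is open in the stack of genus zero nodal maps $\pi$ to $(\CP^1)^{l-i}$ of degree $(1,\dots,1)$ that send $p_\pm$ to the poles. Each line bundle summand of $\pi^*T(\CP^1)^{l-i}(-p_--p_+)$ has degree at least $-1$ on every connected subcurve, so its $H^1$ vanishes. Hence $\fM_I$ is smooth and the nodes have independent smoothing parameters. The map $q$ is a submersion: a vanishing $q_j$ is a smoothing parameter, and the others are moved independently by rescaling the $z_j$.

Each node $\nu$ of a bubble tree, including its attaching node, defines a divisor $D_\nu$ in the universal curve of a versal deformation. It consists of the part of the tree beyond $\nu$, over the locus where $\nu$ persists. Let $w_\nu$ be the total weight of that part. Put $d_0=3E_0+2$ and
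\[
L=\pi^*\cO(d_0,\dots,d_0)\otimes\cO\Big(-\sum_\nu w_\nu D_\nu\Big).
\]
This line bundle is canonically defined on the universal curve over $\fM_I$. Its degree on a bubble is the weight, and its degree on a main component is at least $2$. Thus $H^0(\Sigma,L^k)$ is a holomorphic vector bundle on $\fM_I$ for each $k\geq1$.

Restriction to the main components maps $H^0(\Sigma,L^k)$ to $H^0(S_q,\cO(kd_0,\dots,kd_0))$. For every $q$, the latter has a basis consisting of the distinct monomials $z_i^{kd_0}\cdots z_{j-1}^{kd_0}z_j^a$, with $i\leq j<l$ and $0\leq a\leq kd_0$. For each neck or half neck $j$, let $\gamma_j$ be the coefficient of $z_i^{kd_0}\cdots z_{j-1}^{kd_0}$. When $q_j=0$, this functional is evaluation at the cut. Define
\[
V^{(k)}=\bigcap_j\ker\gamma_j\subset H^0(\Sigma,L^k).
\]

\begin{lemma}\label{lem:V}
The $\gamma_j$ are linearly independent, and $V^{(k)}$ is an additive holomorphic bundle. Let $\Gamma$ be a group of automorphisms of a weighted domain, of order dividing $k$, and let $z\in\Sigma$ not be a cut. Then evaluation $V^{(k)}\to L^k|_{\Gamma z}$ is onto, and its target is the permutation representation $\C[\Gamma z]$.
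\end{lemma}

\begin{proof}
Sections extend from the main components over the bubbles, one bubble at a time. On each bubble $L^k$ has degree at least $k$, so we may prescribe $k$ values there besides the value at the node toward the root. This proves surjectivity when $z$ is not on a main component.

On a main component, sections are polynomials in an affine coordinate with prescribed zeros at the attaching points, of total order at most $kd_0-2$. Up to nonzero factors, the $\gamma_j$ are the coefficients whose exponents are divisible by $kd_0$, except that the extreme coefficient at a cap is omitted. Take the monic polynomial with the prescribed finite zeros, and multiply it by a power of the coordinate. The product involves at most $kd_0-1$ consecutive exponents. We can therefore choose the power so that any one $\gamma_j$ is nonzero and the others vanish; at a nodal cut, do this on both sides and match the values. This proves independence. We can also choose the power so that all $\gamma_j$ vanish and the section generates $L^k$ at $z$; at the pole of a cap, use the extreme power. Since $\Gamma$ fixes the main components pointwise, this completes the proof of surjectivity.

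The stabilizer of $z$ acts on $L_z$ by a character of order dividing $k$, so it acts trivially on $L_z^k$. Finally, $V^{(k)}$ is additive because its elements vanish at the cuts.
\end{proof}

Fix $k$ divisible by the orders of all automorphism groups in the $X_I$, and write $V=V^{(k)}$. Let $B_I$ be the space of weighted domains, with $q$ in the cube, equipped with sections $f=(f_0,\dots,f_r)$ of $L^k$ that have no common zero and satisfy
\begin{equation}\label{eq:norm}
\gamma_j(f)=(1,0,\dots,0)\quad\text{for all }j.
\end{equation}

\begin{lemma}\label{lem:B}
The $B_I$ form a system of orbifolds over cubes. For large $r$, there is a coherent continuous choice $u\mapsto f(u)$ on the $Y_I$ of tuples satisfying \eqref{eq:norm}, with no common zero when $u\in X_I$.
\end{lemma}

\begin{proof}
With complex $q$ allowed, $B_I$ is open in an affine bundle over $\fM_I$ modelled on $V^{r+1}$. So it is smooth and $q$ is a submersion. The map $(\pi,[f]):\Sigma\to(\CP^1)^{l-i}\times\CP^r$ is stable. It determines the weights, and it determines $f$ up to a scalar, which \eqref{eq:norm} fixes. For given levels we thus have a monomorphism to the stack of stable maps, which is separated and Deligne--Mumford \cite{BM}. So we have a Hausdorff complex orbifold. On a face, \eqref{eq:norm} makes the tuples on the two sides match at the cut, so the $B_I$ form a system.

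Choose any coherent $f_0$ with all $\gamma_j(f_0)=1$. It is nonzero at the cuts. For $u\in X_I$, Lemma \ref{lem:V} and averaging show that the $\mathrm{Aut}(u)$-invariant elements of $V$ have no common zero away from the cuts. By Lemma \ref{lem:coh}(a) they are values of coherent sections. Having no common zero is an open condition, so by compactness finitely many sections $f_1,\dots,f_r$ suffice.
\end{proof}

We use $f(u)$ to regard $X_I$ as a space of pairs $(b,u)$ with $b\in B_I$.

\subsection{The gluing theorem}\label{sec:gluing}

A \emph{perturbation datum} is a complex bundle $E\to B_I$ with complex linear maps
\[
\lambda_b:E_b\to C^\infty(\Sigma_b\times M,\ \Lambda^{0,1}T^*\Sigma_b\otimes_\C TM).
\]
They must be smooth in $b$, invariant under isomorphisms, and zero near the nodes and cuts of the universal curve. The \emph{thickening} $T_I$ is the space of triples $(b,u,e)$, with $e\in E_b$ and the same asymptotics as before, that solve \eqref{eq:floer} with the term $\lambda_b(e)(z,u(z))$ added. It carries the Gromov topology and contains $X_I$, where $e=0$. The linearization in $(u,e)$ at a point of $X_I$ is $D_u+\lambda$. Here $D_u$ maps $W^{1,p}$ vector fields, matching at the nodes of the bubble trees, to $L^p$ forms, for a fixed $p>2$.

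We also need a path of operators ending at a complex linear one. Choose a unitary connection $\nabla$ on $TM$, and a real number $\varkappa$ such that $J\nabla_t+\varkappa$ is invertible along each $y_j$. Let $\zeta$ be a fixed cutoff function supported in the necks, equal to $0$ within distance $1$ of the cores and to $1$ beyond distance $2$. For $u\in X_I$ and $\theta\in[0,1]$, put
\[
D^1_u\xi=(\nabla\xi+\zeta\varkappa\,\xi\,ds)^{0,1},\qquad
D^\theta_u=D_u^1+(1-\theta)(1-\zeta)(D_u-D_u^1).
\]
These Cauchy--Riemann operators have fixed nondegenerate asymptotics at the cuts, and $D^1_u$ is complex linear. By Lemma \ref{lem:compact}, $D^0_u=D_u$ on every bubble.

\begin{theorem}[Gluing and orientations \cite{Pardon,FH}]\label{thm:gluing}
Work over uniformizing charts of $B_I$.
\begin{enumerate}
\item[(G1)] Suppose the linearization in $(u,e)$ is onto at a point of $T_I$, with kernel $K$. Near that point, $T_I$ is homeomorphic over $B_I$ to an open subset of $B_I\times K$.
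\item[(G2)] Surjectivity is an open condition. Where it holds, the kernels form a vector bundle, topologized by smooth convergence away from the nodes and cuts. The same is true for $D_u^\theta+\lambda$ over $X_I\times[0,1]$.
\item[(G3)] The determinant lines of $D_u$ over $X_{0,m+1}$, $X_{0j}$ and $X_{j,m+1}$ can be oriented so that each face of $X_{0,m+1}$ has the product orientation. On $X_{0,m+1}$, the index of $D_u$ is $2n+2c_1(A)$, where $A$ is the spherical class of the glued map. On the other two spaces, its parity depends only on $j$.
\end{enumerate}
\end{theorem}

This is the usual topological gluing theorem for nodes and nondegenerate orbits \cite[Appendices B and C]{Pardon}, together with its linear part and coherent orientations; see also \cite{FH}, and \cite[Theorem 6.1]{AMS} for the formulation over a base. The domains in \cite{Pardon} carry stabilizing marked points, which can be added to any local family. Our caps are compact smooth parts of the domain and play no role in the gluing. The earlier proofs of Theorem \ref{thm:main} rely on the same theorem. We need no differentiability in the gluing parameters.

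\subsection{Embedding the thickening}

Let $W\to B_I$ be a complex bundle. Let $\Omega_b(z,y)$ be a $W_b$-valued $2$-form in $z\in\Sigma_b$, depending on $y\in M$, with the same smoothness, invariance and support conditions as $\lambda$. Put
\[
\mu_b(u)=\int_{\Sigma_b}\Omega_b(z,u(z)),\qquad F=E\oplus W,\qquad\Psi(b,u,e)=(e,\mu_b(u))\in F_b.
\]
Let $\mu^\theta$ be the straight path from the derivative $\mu^0=d\mu_b$ to its complex linear part $\mu^1$.

We call $\lambda$ and $\Omega$ \emph{coherent} if on a face they are the direct sums of the data on the two sides of the cut. Lemma \ref{lem:coh}(a) applies to them with the same proof, since the universal curve is locally trivial away from its nodes.

\begin{lemma}\label{lem:data}
There are additive holomorphic bundles $E,W$ and coherent $\lambda,\Omega$ with the following properties.
\begin{enumerate}
\item[(i)] Over $X_I$, the operators $D_u+\lambda$ and $D_u^\theta+\lambda$ are onto.
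\item[(ii)] Their kernels $K$ and $K^\theta$ inject into $F$, by $(\xi,e)\mapsto(e,\mu^0\xi)$ and $(\xi,e)\mapsto(e,\mu^\theta\xi)$ respectively.
\item[(iii)] Near each point of $X_I$, the space $T_I$ has coordinates in $B_I\times K$ in which $\Psi$ is differentiable in the second variable, with jointly continuous derivative. At the given point this derivative is the injection in (ii).
\item[(iv)] If $(b,u)$ and $(b,u')$ represent points of $X_I$, and $u\neq u'$ as maps on $\Sigma_b$, then $\mu_b(u)\neq\mu_b(u')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $k'$ divisible by the orders of the isotropy groups of the $B_I$ along the images of the $X_I$. Both $E$ and $W$ will be sums of copies of $V^{(k')}$, and we choose $E$ first. Conditions (i) and (ii) are open by (G2), and they persist when we add summands to $E$ and $W$ respectively. By compactness it suffices to achieve them for one operator at one point $(b,u)$. The operators split at cuts, so by Lemma \ref{lem:coh}(a) we may assume that this point is on no face. It is enough to give data at $b$ that are invariant under its isotropy group $\Gamma$, since these extend to germs by averaging.

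All but finitely many $z\in\Sigma_b$ have a small disc neighborhood, free of special points, that is fixed pointwise by the stabilizer of $z$ and is disjoint from its other translates. Forms supported in such discs span a dense subspace of $L^p$, so finitely many of them span the cokernel. Each is the restriction to the graph of $u$ of a form $\alpha$ on the disc times $M$. For each one, add a summand to $E$ and let $\lambda_b$ on it be the surjection $V^{(k')}\to\C[\Gamma z]$ of Lemma \ref{lem:V} followed by $gz\mapsto g_*\alpha$. This gives (i).

For (ii), suppose $(\xi,0)$ is a nonzero element of the kernel. Choose such a $z$ with $\xi(z)\neq0$. Choose $\varphi:M\to\C$ whose differential at $u(z)$ is complex linear and nonzero on $\xi(z)$, and a bump $2$-form $\varpi$ at $z$ of integral one. Split the surjection above equivariantly, to regard the basis vectors $[gz]$ of $\C[\Gamma z]$ as elements of $V^{(k')}$. Add a summand to $W$ with
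\[
\Omega_b=\sum_{gz\in\Gamma z}\varphi(y)\,g_*\varpi\otimes[gz].
\]
For a concentrated bump, the $[z]$-component of $\mu^\theta\xi$ is close to $d\varphi(\xi(z))\neq0$. Finitely many such steps give (ii).

For (iii), regard $K$ as a subspace of $F$ at the given point, trivialize $F$, and choose a linear projection $\pr:F\to K$. The fibers of $T_I\to B_I$ near this point are smooth manifolds whose tangent spaces are the kernels. By (G2), $\pr\circ\Psi$ is a local diffeomorphism on each fiber. In a product chart given by (G1), it embeds a small closed ball of the central fiber. On the same ball in nearby fibers, it therefore has degree $\pm1$ over all values near the central value. Its local degrees on a ball all have the same sign, so each such value has exactly one preimage. Thus $(b,\pr\circ\Psi)$ are coordinates. In them, the derivative of $\Psi$ is the inverse of $\pr$ on the image in $F$ of the kernel, which is continuous by (G2).

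Finally, the triples $(b,u,u')$ in (iv), with $u=u'$ allowed, form a compact space up to isomorphism. By (iii), the assertion holds near the locus $u=u'$. At any other triple, use the last displayed formula with $\varphi(u(z))\neq\varphi(u'(z))$. Finitely many further summands suffice.
\end{proof}

\subsection{The obstruction bundle}

Let $U_I$ be the total space of $W\to B_I$. These spaces form a system of orbifolds over cubes. By (iv), the map $(b,u)\mapsto(b,\mu_b(u))$ embeds $X_I$ in $U_I$ and preserves isotropy groups. By (ii), $K$ and $K^\theta$ are coherent subbundles of $F$ over $X_I$.

\begin{lemma}\label{lem:ob}
Add a suitable trivial summand to $W$, with $\Omega=0$ on it. Near $X_I\subset U_I$ there are then coherent smooth subbundles $G,Q\subset F$ and a coherent smooth real linear map $\iota:G\oplus Q\to F$ such that:
\begin{itemize}
\item $G$ is the image of a coherent admissible projection;
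\item $Q$ is the image of a coherent smooth real projection, and isotropy groups act trivially on it;
\item along $X_I$, the map $\iota$ is an isomorphism onto a complement of $K$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a coherent Hermitian metric on $F$. Over $X_I$, the bundle $G_0=(K^1)^\perp$ is complex. Subdivide $[0,1]$ finely, in the same way for all $I$, and compose the orthogonal projections between successive $(K^\theta)^\perp$. This gives a coherent real isomorphism $\psi:G_0\to(K^0)^\perp$.

The \emph{moving part} of a representation is the subspace of vectors whose average is zero. Automorphisms fix the main components pointwise, so a vector field in the moving part vanishes on them. Since $D_u^0=D_u$ on the bubbles, $K$ and $K^0$ have the same moving part. Hence the map $K\oplus G_0\to F$, given by inclusion and $\psi$, is an isomorphism on moving parts.

Its kernel thus consists of invariant vectors, and the kernel injects into $G_0$. Invariant vectors are detected by invariant functionals. By Lemma \ref{lem:coh}(a) and compactness, there is a coherent map $\eta$ from $F$ to a sum of copies of the trivial additive bundle $\C^{l-i}$ that is injective on the images of all these kernels in $G_0$. Add this sum to $W$ and replace $\psi$ by $(\psi,\eta)$. Now $K\oplus G_0\to F$ is injective, and the orthogonal complement $Q_0$ of its image has no moving part.

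Use Lemma \ref{lem:coh}(c) to approximate the orthogonal projection onto $G_0$ by an admissible endomorphism, and that onto $Q_0$ by a smooth real one. Let $G$ and $Q$ be the images of their spectral projections, as in Lemma \ref{lem:proj}. Extend $\psi$ and the inclusion of $Q_0$ by zero to a map $F\oplus F\to F$, approximate it smoothly, and restrict it to obtain $\iota$. Spectral projections commute with direct sums, so everything is coherent. The last two properties survive a close approximation.
\end{proof}

\subsection{Global Kuranishi charts}

Put $\Ob=G\oplus Q\oplus V^{r+1}$. A section of $\Ob$ is \emph{admissible} if its $Q$-component is smooth and its other components are admissible.

\begin{proposition}\label{prop:chart}
There are compact neighborhoods $C_I$ of $X_I$ in $U_I$ satisfying \eqref{eq:C}, and a coherent continuous section $\sigma$ of $\Ob$ over them, whose zero set is identified with a neighborhood of $X_I$ in $Y_I$. Moreover,
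\[
\dim U_I-\rank\Ob=\ind D_u+(l-i-1).
\]
\end{proposition}

\begin{proof}
Given $x=(b,v)\in U_I$, consider the equation
\begin{equation}\label{eq:reduce}
\Psi(b,u,e)-(0,v)=\iota_x(o)
\end{equation}
in the unknowns $(b,u,e)\in T_I$ and $o\in(G\oplus Q)_x$. Each point of $X_I$ is a solution with $o=0$. There the derivative in the unknowns is an isomorphism $K\oplus G\oplus Q\to F$. Apply Lemma \ref{lem:data}(iii) and the implicit function theorem with continuous parameters. They show that the projection from the solution space to $U_I$ is a local homeomorphism in charts along $X_I$. It is injective on the compact set $X_I$ and preserves isotropy there, so it is an isomorphism between neighborhoods of $X_I$.

We obtain a continuous section $o(x)$ of $G\oplus Q$. On a face, \eqref{eq:reduce} splits into the equations for the two sides, so by uniqueness $o$ is coherent near the $X_I$. Choose the $C_I$ inside these neighborhoods, by induction on $l-i$, so that \eqref{eq:C} holds.

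We have $o(x)=0$ exactly when $e=0$ and $v=\mu_b(u)$. Stability, weights and the normalization of the action persist near $X_I$. So near $X_I$, the set $o^{-1}(0)$ is the space of trajectories $u$ equipped with a tuple $f$ close to $f(u)$. On it, $f-f(u)$ is a coherent section of $V^{r+1}$. Extend this section by Lemma \ref{lem:coh}(b), and put $\sigma=(o,f-f(u))$.

For the last assertion, all ranks being real, we have $\rank(G\oplus Q)=\rank W-\ind D_u$. A general domain has no bubbles, so $\dim B_I=(l-i-1)+\rank V^{r+1}$.
\end{proof}

\section{An integer pairing via admissible perturbations}

From now on, spaces without a subscript refer to $I=(0,m+1)$. We may shrink $C$ freely. The isomorphism $K\oplus G\oplus Q\cong F$ and (G3) orient $Q$, and hence $\Ob$. The same applies to the intervals $(0,j)$ and $(j,m+1)$.

\subsection{The equations}

Let $M'=M\times\{1,\dots,R\}$, with a smooth triangulation. On $\sigma^{-1}(0)$ we have the functions $a_j^\pm$, and maps $\ev_\pm$ to $M'$ that record $u(p_\pm)$ and the level. Embed $M'$ in a Euclidean space. Attach each $a_j^\pm$ to the core on which it is defined, $\ev_-$ to $Z_0$, and $\ev_+$ to $Z_m$. Together they form a coherent section of a trivial additive bundle. Extend it over the $C_I$ by Lemma \ref{lem:coh}(b).

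Choose a smooth $g:\R^2\to[-1,\frac12]$ that equals $-1$ on $[-2\delta,2\delta]^2$ and $\frac12$ outside $[-3\delta,3\delta]^2$. Choose a smooth nondecreasing $\chi:\R\to[0,1]$ with $\chi(0)=0$, $\chi(\frac12)=\frac12$ and $\chi(1)=1$. The space
\[
\widetilde U=\{(x,\tau)\in U\times\R^m:\ q_j(x)=\chi(\tau_j)\text{ for all }j\}
\]
is an oriented smooth orbifold without boundary, with charts in $\C^d\times\R^m$. For $\rho\in[0,1]$ and $x\in C$, consider
\begin{equation}\label{eq:main}
\sigma(x)=0,\qquad\tau_j=(1-\rho)\,g(a_j^--A_j,\,a_j^+-A_j)+2\rho\quad(1\leq j\leq m).
\end{equation}
At $\rho=0$ these equations break neck $j$ whenever the action across it is close to $A_j$. At $\rho=1$ they switch the Hamiltonian off.

If a solution has $q_j<\frac12$, then $\tau_j<\frac12$, so the value of $g$ is less than $\frac12$ and $\dev_j\leq3\delta$. Thus all solutions lie over $X$. Since $C$ is compact and $\tau$ is bounded, the solutions of any sufficiently $C^0$-close system are as close as we like to solutions of \eqref{eq:main}. In particular, they form a compact set over the interior of $C$.

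\subsection{Transversality}

\begin{lemma}\label{lem:gen}
There are coherent admissible sections $\sigma_1,\dots,\sigma_p$ of $\Ob$ with the following property. Finitely many charts cover $X$, and in each of them, centered at $y$ say,
\[
\sum_a\alpha_a\sigma_a=\sum_ic_iP_i+c'.
\]
Here the $P_i$ generate the equivariant polynomial maps to $(G\oplus V^{r+1})_y$, and $\alpha\mapsto(c,c')$ is a smoothly varying linear surjection $\R^p\to\C^g\oplus Q_y$.
\end{lemma}

\begin{proof}
Fix $y\in X$. At each of its pieces choose a chart, and trivialize $\Ob$ using Lemma \ref{lem:proj}. The product of these extends to a chart and trivialization at $y$, with the vanishing $q_j$ as additional coordinates. The isotropy group of $y$ is the product of those of its pieces. So we may take for the $P_i$ the union of the lists of generators for the pieces.

By Lemma \ref{lem:coh}(a), followed by projection to $G$, there is for each $P_a$ a coherent admissible section that equals $P_a$ near $y$ when the additional coordinates vanish. Write it as $\sum_ic_iP_i$, and let $c_i^0$ be $c_i$ with those coordinates set to zero. Since $\sum_ic_i^0P_i=P_a$, the section also equals $P_a+\sum_i(c_i-c_i^0)P_i$. In this expression its coefficient vector at $y$ is the $a$th basis vector.

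Include these sections, their multiples by $\sqrt{-1}$, and coherent smooth sections of $Q$ that span $Q_y$. The last exist because the isotropy acts trivially on $Q_y$. Then $\alpha\mapsto(c,c')$ is onto at $y$, and hence near $y$. Further admissible sections do not spoil this, so compactness finishes the proof.
\end{proof}

Shrink $C$ into the union of these charts. By Lemma \ref{lem:coh}(c) and projection to $\Ob$, approximate $\sigma$ by a coherent admissible section $\sigma_0$. Replace $a_j^\pm$ and $\ev_\pm$ by coherent smooth approximations. Now introduce three kinds of small parameters:
\begin{itemize}
\item replace $\sigma$ by $\sigma_\alpha=\sigma_0+\sum\alpha_a\sigma_a$;
\item add a constant to the right side of the equation for each $\tau_j$;
\item add constant vectors to $\ev_\pm$, and then retract to $M'$.
\end{itemize}
The perturbed data are coherent for every value of the parameters.

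For oriented closed simplices $\Delta,\Delta'$ of $M'$, let $\mathcal Z_\rho(\Delta,\Delta')$ be the set of \emph{free} solutions of the perturbed equations with $\ev_-\in\Delta$ and $\ev_+\in\Delta'$. By Proposition \ref{prop:chart} and (G3), its expected dimension is the locally constant function
\begin{equation}\label{eq:dim}
\dim\Delta+\dim\Delta'-2n+2c_1(A).
\end{equation}
Let $\mathcal Z_{[0,1]}(\Delta,\Delta')$ be the corresponding set with $\rho$ variable. Its expected dimension is greater by one.

\begin{proposition}\label{prop:sard}
For almost all parameters, $\mathcal Z_0$, $\mathcal Z_1$ and $\mathcal Z_{[0,1]}$ are cut out transversely over every pair of open simplices, and their parts of expected dimension at most one are compact.
\end{proposition}

\begin{proof}
Work in a chart of Lemma \ref{lem:gen}, with coordinates $(z,\tau)\in\C^d\times\R^m$, and write $\sigma_\alpha=\sum c_iP_i+c'$. The map $(z,\tau,\alpha)\mapsto(z,c,c')$ is a submersion. By Lemma \ref{lem:FO}, the free zeros of the family $\sigma_\alpha$ form a transversely cut out submanifold of codimension $\rank\Ob$. Their non-free limit points lie in finitely many submanifolds of codimension at least $\rank\Ob+2$.

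The other parameters make the equations for $\tau$ and the incidence conditions transverse on all of these submanifolds. Apply Sard's theorem to the projections of the resulting manifolds to the parameter space. At a common regular value, the free solutions are transverse. Their non-free limit points lie in manifolds whose dimension is at least two less than the expected dimension. If the expected dimension is at most one, there are no such limit points.
\end{proof}

Fix such parameters. For $\rho=0,1$, let $\Phi_\rho(\Delta,\Delta')\in\Z$ be the signed count of the zero-dimensional part of $\mathcal Z_\rho(\Delta,\Delta')$. The one-dimensional parts above are compact oriented manifolds. Their boundary lies over the codimension one faces of $\Delta\times\Delta'$ and, when $\rho$ varies, over $\rho=0,1$. Hence $\Phi_0$ and $\Phi_1$ are cohomologous cocycles on the complex $C_*(M')\otimes C_*(M')$ formed from simplicial chains. By \eqref{eq:dim}, we may regard them as homotopic maps of $\Z/2N$-graded complexes
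\[
\Phi_0\simeq\Phi_1:\ C_*(M')\longrightarrow C^{2n-*}(M').
\]

\section{The rank estimate and proof of the integral Arnol'd conjecture}

We take the approximations and parameters of the last section sufficiently small.

\begin{proposition}\label{prop:qis}
$\Phi_1$ is a quasi-isomorphism.
\end{proposition}

\begin{proof}
At $\rho=1$ all $q_j$ equal $1$, so $\beta=0$. The unperturbed solutions are $J$-holomorphic, and their area is the left level minus the right level. There are none when this difference is negative, so $\Phi_1$ is block triangular with respect to the $R$ copies of $M$.

When the levels agree, the solutions are the constant maps. Their domain is smooth, they have no isotropy, and $D_u$ is onto. Work near them in the slice $q=(1,\dots,1)$. The domain is fixed there, so the section $o$ is smooth by the ordinary implicit function theorem. By \eqref{eq:reduce}, its derivative in $v$ is, up to sign, the composite $W\to F/K\cong G\oplus Q$. This is onto because $K\to E$ is onto. So $o^{-1}(0)$ is a transversely cut out manifold of pairs $(f,u)$ with $u\in M$. In it, $f-f(u)$ cuts out a continuous graph over $M$.

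Smoothing $f(u)$ and extending off $o^{-1}(0)$ gives a transverse section close to $\sigma$ whose zero set is a copy of $M$. A generic homotopy close to the linear one joins it to $\sigma_\alpha$ and has compact zero set. So $(\ev_-,\ev_+)$ takes the perturbed zero set to $\pm$ the class of the diagonal in $M\times M$. Each diagonal block of $\Phi_1$ therefore induces Poincar\'e duality up to sign.
\end{proof}

\begin{proposition}\label{prop:rank}
$\rank\Phi_0\leq m$.
\end{proposition}

\begin{proof}
Call $j$ \emph{good} for a perturbed solution at $\rho=0$ if both smoothed functions satisfy $|a_j^\pm-A_j|<2\delta$. Unperturbed solutions have all $q_j\leq\frac12$, so by Lemma \ref{lem:pigeon} every perturbed solution has a good index. If $j$ is good, then $\tau_j$ is a fixed constant close to $-1$, and $q_j=0$.

Let $\mathcal S_j$ be the finite set of all $(x,\tau,\Delta,\Delta')$ counted by $\Phi_0$ whose least good index is $j$. For such an element $x=(x_-,x_+)\in C_{0j}\times C_{j,m+1}$, and we split it into halves
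\[
(x_-,\tau_1,\dots,\tau_{j-1},\Delta)\qquad\text{and}\qquad(x_+,\tau_{j+1},\dots,\tau_m,\Delta').
\]
Where $\tau_j<0$, the orbifold $\widetilde U$ is locally the product of the two corresponding orbifolds and the $\tau_j$-axis. By coherence, every equation other than the one fixing $\tau_j$ involves only one half. The conditions that $x$ is free and that $j$ is the least good index also split into a condition on each half. The linearization is block diagonal and invertible, so each block is invertible.

Now combine the left half of one element of $\mathcal S_j$ with the right half of another. The result is close to $X_{0j}\times X_{j,m+1}\subset X$, so it lies over $C$. It satisfies all the conditions just listed, so it belongs to $\mathcal S_j$. Thus $\mathcal S_j=\mathcal S_j^-\times\mathcal S_j^+$, where $\mathcal S_j^\pm$ are the sets of halves.

By (G3), the sign of an element is the product of the signs of its halves and a reordering sign. The last depends only on $j$ and on the parities of $\dim\Delta$, $\dim\Delta'$, and the ranks of $K$ and $Q$ on the two sides. On each side these parities equal that of $\ind D_u$, because the block is invertible and $E,F,G$ are complex. By (G3) they are determined by $j$. The contribution of $\mathcal S_j$ to $\Phi_0(\Delta,\Delta')$ is therefore
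\[
\pm\,n_j^-(\Delta)\,n_j^+(\Delta'),
\]
where $n_j^\pm$ are the signed counts of halves and the sign depends only on $j$. This matrix has rank at most one, and $\Phi_0$ is the sum of these $m$ matrices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:qis}, $\Phi_0$ is a quasi-isomorphism. The homology of $M'$ has invariants $Rb_i$ and $Rt_i$. Lemma \ref{lem:rank}, Proposition \ref{prop:rank} and \eqref{eq:m} give
\[
R\cdot\rk_N(M)\ \leq\ \rank\Phi_0\ \leq\ m\ \leq\ |\cP|\,(R+2\|H\|+2)+1 .
\]
Divide by $R$ and let $R\to\infty$.
\end{proof}

\section{The cyclic grading is necessary}\label{sec:example}

This section is not used above. We show that $\rk_N$ cannot be replaced by its $\Z$-graded version $\rk_0$. This fact, and the method of combining a Hamiltonian involution with torsion at two primes, are from \cite{OAI}; only the choice of manifolds is different.

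For $p=2,3$, take a smooth projective surface $S_p\subset\CP^5$ with fundamental group $\Z/p$ \cite{Serre}. Its torsion is $\Z/p$ in $H_1$ and in $H_2$. General translates of these surfaces are disjoint. Blow up $\CP^5\times\CP^3$ along disjoint centers: four copies of $S_2\times\mathrm{pt}$, five of $S_2\times\CP^2$, and eight of $S_3\times\CP^1$. The result $Y$ is simply connected and K\"ahler.

Write $[k]=1+z+\dots+z^{k-1}$. By the blow-up formula, the torsion of $Y$ consists of $(\Z/2)^{u_j}\oplus(\Z/3)^{v_j}$ in each of the degrees $2j+3$ and $2j+4$, where
\[
u=\sum u_jz^j=4[5]+5[3]^2,\qquad v=\sum v_jz^j=8[2][4],\qquad u-v=(1-z+z^2)^2 .
\]
This group needs $\max(u_j,v_j)=\frac12(u_j+v_j+|u_j-v_j|)$ generators. The complex quadrics $Q^3$ and $Q^2$ have free, even homology. With $z$ in degree two, their Poincar\'e polynomials are $[4]$ and $[2]^2$, both of total rank four. We compute
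\[
(u-v)[4]=1-z+2z^2+2z^5-z^6+z^7,\qquad(u-v)[2]^2=1+2z^3+z^6 .
\]
The absolute values of the coefficients sum to $8$ and $4$. The K\"unneth formula now gives
\[
\rk_0(Y\times Q^3)-\rk_0(Y\times Q^2)=2(8-4)=8.
\]

The element $\mathrm{diag}(1,-1,-1,-1,-1)$ of $SO(5)$ gives a Hamiltonian involution $\psi$ of $M=Y\times Q^3$ with fixed set $Y\times Q^2$. By Smale's theorem for simply connected manifolds of dimension at least six \cite{Smale}, this fixed set has a Morse function with $\rk_0(Y\times Q^2)$ critical points. Extend it to a $\psi$-invariant function on $M$, with Hamiltonian flow $\varphi^t$.

For small $t>0$, the fixed points of $(\psi\varphi^t)^2=\varphi^{2t}$ are critical points \cite{Yorke}. So the fixed points of $\psi\varphi^t$ are the critical points lying on $Y\times Q^2$, which by invariance are those of the Morse function. They are nondegenerate: along $Y\times Q^2$ by the Morse condition, and in the normal directions because the eigenvalues are close to $-1$. Hence $\psi\varphi^t$ is a nondegenerate Hamiltonian diffeomorphism with $\rk_0(M)-8$ fixed points.

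\begin{thebibliography}{AMS}

\bibitem[AMS]{AMS} M. Abouzaid, M. McLean and I. Smith, \emph{Complex cobordism, Hamiltonian loops and global Kuranishi charts}, arXiv:2110.14320.

\bibitem[BX1]{BX1} S. Bai and G. Xu, \emph{A new transversality condition on orbifolds and integer-valued Gromov--Witten type invariants}, arXiv:2201.02688.

\bibitem[BX2]{BX2} S. Bai and G. Xu, \emph{Arnold conjecture over integers}, arXiv:2209.08599.

\bibitem[BX3]{BX3} S. Bai and G. Xu, \emph{Integral Hamiltonian Floer theory: Foundations}, arXiv:2606.15847.

\bibitem[BM]{BM} K. Behrend and Yu. Manin, \emph{Stacks of stable maps and Gromov--Witten invariants}, Duke Math. J. 85 (1996).

\bibitem[Cos]{Cos} K. Costello, \emph{Higher genus Gromov--Witten invariants as genus zero invariants of symmetric products}, Ann. of Math. 164 (2006).

\bibitem[FW]{FW} B. Filippenko and K. Wehrheim, \emph{A polyfold proof of the Arnold conjecture}, Selecta Math. 28 (2022); arXiv:1810.06180.

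\bibitem[FH]{FH} A. Floer and H. Hofer, \emph{Coherent orientations for periodic orbit problems in symplectic geometry}, Math. Z. 212 (1993).

\bibitem[FO1]{FO1} K. Fukaya and K. Ono, \emph{Arnold conjecture and Gromov--Witten invariant}, Topology 38 (1999), 933--1048.

\bibitem[FO2]{FO2} K. Fukaya and K. Ono, \emph{Floer homology and Gromov--Witten invariant over integer of general symplectic manifolds: summary}, Adv. Stud. Pure Math. 31 (2001).

\bibitem[Giv]{Giv} A. Givental, \emph{Equivariant Gromov--Witten invariants}, Internat. Math. Res. Notices (1996).

\bibitem[OAI]{OAI} OpenAI, \emph{Hamiltonian fixed points below the stable Morse number}, preprint, 5 October 2026, github.com/openai/math.

\bibitem[Pa]{Pardon} J. Pardon, \emph{An algebraic approach to virtual fundamental cycles on moduli spaces of pseudo-holomorphic curves}, Geom. Topol. 20 (2016), 779--1034.

\bibitem[Pk]{Parker} B. Parker, \emph{Integral counts of pseudo-holomorphic curves}, arXiv:1309.0585.

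\bibitem[PSS]{PSS} S. Piunikhin, D. Salamon and M. Schwarz, \emph{Symplectic Floer--Donaldson theory and quantum cohomology}, in Contact and Symplectic Geometry, Cambridge Univ. Press, 1996.

\bibitem[Rez]{Rez} S. Rezchikov, \emph{Integral Arnol'd conjecture}, arXiv:2209.11165.

\bibitem[Se]{Serre} J.-P. Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium Internacional de Topolog\'ia Algebraica, Mexico City, 1958.

\bibitem[Sm]{Smale} S. Smale, \emph{On the structure of manifolds}, Amer. J. Math. 84 (1962).

\bibitem[Yo]{Yorke} J. Yorke, \emph{Periods of periodic solutions and the Lipschitz constant}, Proc. Amer. Math. Soc. 22 (1969).

\end{thebibliography}
\end{document}
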